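\documentclass[11pt, twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate,hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb C\mathrm P}

\begin{document}
\title[Counterexamples to the Cappell--Shaneson Conjecture]{Counterexamples to the Cappell--Shaneson Conjecture on Periodic Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smith \cite{Smith} asked whether a smooth action of a finite group on a sphere with two fixed points has the same tangential representation at both. An action is of Smith type if every subgroup has a discrete or connected fixed set. For such actions, Sanchez \cite{Sanchez} showed that the answer is yes when the group has odd order. Cappell and Shaneson \cite{CS80,CS82} found cyclic actions of Smith type for which the answer is no, and they conjectured that the two representations are always topologically similar. We disprove this conjecture. For every $n$ which is divisible by $8$ and is not a power of $2$, we construct a diffeomorphism of $S^{13}$ of period $n$ and of Smith type whose derivatives at its two fixed points are not topologically conjugate. When $n\equiv 8$ modulo $16$, the two representations remain topologically distinct after any representation is added to both.
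\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let a finite group $G$ act smoothly on a manifold. The tangent space at a fixed point is a real representation of $G$, and it describes the action near that point. In \cite{Smith}, Smith asks whether these representations are isomorphic when the manifold is a sphere and there are exactly two fixed points. We will be concerned with a weaker way of comparing them.

\begin{definition}
Two real representations $V$ and $W$ of $G$ are \emph{topologically similar} if there is an equivariant homeomorphism $V\to W$. They are \emph{stably topologically similar} if $V\oplus U$ and $W\oplus U$ are topologically similar for some representation $U$. A smooth action is \emph{of Smith type} if the fixed set of each subgroup is discrete or connected.
\end{definition}

Topologically similar representations of a group of odd order are isomorphic, by Hsiang--Pardon \cite{HsiangPardon} and Madsen--Rothenberg \cite{MadsenRothenberg}. Cappell and Shaneson \cite{CS81} show that this fails for cyclic groups of order $4q$ with $q>1$.

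\subsection{Actions of Smith Type}
Atiyah--Bott \cite{AtiyahBott} and Milnor \cite{Milnor} answer Smith's question affirmatively for semifree actions. Sanchez \cite{Sanchez} extends this to actions of Smith type of groups of odd order. The hypothesis is needed. Petrie \cite{Petrie} and Dovermann--Petrie \cite{DovermannPetrie} construct actions of groups of odd order, not of Smith type, with different representations at the two fixed points.

The situation changes when the order is divisible by $4$. In \cite{CS80,CS82}, Cappell and Shaneson construct actions of Smith type of $\Z/4q$, for $q>1$, whose two representations are not isomorphic. These representations are nevertheless topologically similar, and they propose the following modification of Smith's question. We refer to \cite{AdemDavis} for a survey of the parallel between the two problems.

\begin{conjecture}[Cappell--Shaneson]
If a finite cyclic group acts smoothly on a sphere and the action is of Smith type, then the representations at any two fixed points are topologically similar.
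\end{conjecture}

Adding a summand can make two representations topologically similar. For instance, there are nonlinear similarities in dimension six which do not exist without their trivial summand \cite{CSSW}. One may therefore ask for less.

\begin{question}\label{question: stable}
Are the representations at the fixed points of such an action at least stably topologically similar?
\end{question}

\subsection{Main Results}
Throughout, $n=2^am$ with $a\ge3$ and $m>1$ odd, and $G$ is cyclic of order $n$ with generator $\gamma$. Write $G=P\times C$, where $|P|=2^a$ and $|C|=m$. Let $t$ be the complex character with $t(\gamma)=e^{2\pi i/n}$. It factors as $t=u\omega$, where $u$ is trivial on $C$ and $\omega$ is trivial on $P$. Let $\sigma$ be the real sign representation, and put $t'=\sigma t$ and $u'=\sigma u$. For $r\ge4$, define real representations of dimension $2r+5$ by
\[
V=\sigma\oplus2u\oplus2t'\oplus(r-2)t,\qquad W=\sigma\oplus2u'\oplus rt.
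\]

\begin{restatable}{theorem}{Realization}\label{thm: realization}
The group $G$ acts smoothly and effectively on a homotopy sphere $\Sigma$ of dimension $2r+5$ so that the following hold.
\begin{enumerate}
\item There are exactly two fixed points, and their representations are $V$ and $W$.
\item The fixed set of a nontrivial subgroup is this pair of points, a circle, or a connected $5$-manifold.
\end{enumerate}
If $r=4$, then $\Sigma$ is diffeomorphic to $S^{13}$.
\end{restatable}

These actions disprove the conjecture.

\begin{restatable}{theorem}{Counterexample}\label{thm: counterexample}
Suppose $n$ is divisible by $8$ and is not a power of $2$. Then $S^{13}$ has a diffeomorphism of period $n$ which generates an action of Smith type, has exactly two fixed points, and has derivatives at these points which are not topologically conjugate.
\end{restatable}

They also give a negative answer to Question \ref{question: stable}.

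\begin{restatable}{theorem}{Stable}\label{thm: stable}
If moreover $n\equiv8$ modulo $16$, the diffeomorphism may be chosen so that the representations at its fixed points are not stably topologically similar.
\end{restatable}

\begin{example}
The smallest period covered is $24$. Write $\rho(j)$ for the rotation of the plane through $2\pi j/24$. Up to linear conjugacy, the two derivatives are the block diagonal matrices
\begin{gather*}
\operatorname{diag}\big(-1,\rho(9),\rho(9),\rho(11),\rho(11),\rho(1),\rho(1)\big),\\
\operatorname{diag}\big(-1,\rho(3),\rho(3),\rho(1),\rho(1),\rho(1),\rho(1)\big).
\end{gather*}
\end{example}

\begin{remark}
The construction uses the odd factor $m$, and it uses $a\ge3$ to ensure that $u$ and $u'$ differ as real representations. We do not decide the conjecture for periods which are powers of $2$ or are congruent to $4$ modulo $8$.
\end{remark}

\subsection{Outline}
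The representations $V$ and $W$ are distinguished by their $C$-fixed subspaces, which are five-dimensional. In Section \ref{section: fixed set}, we realize these subspaces at the two fixed points of a $P$-action on a mod $m$ homology $5$-sphere $X$. In Section \ref{section: normal bundle}, we embed $X$ in a linear $P$-sphere with complex normal bundle and let $C$ act on this bundle by scalars.

It remains to extend the action over the complement. The method is that of the converses to Smith theory of Jones \cite{Jones} and Assadi--Browder \cite{AssadiBrowder}; see also \cite{Weinberger}. Here it must be carried out in the presence of $P$. The two linking lens spaces have different Reidemeister torsions, and in Section \ref{section: torsion} we choose the homology of $X$ so as to compensate for the difference. In Section \ref{section: surgery}, we deduce that the finiteness and surgery obstructions vanish, and we prove Theorem \ref{thm: realization}. Theorems \ref{thm: counterexample} and \ref{thm: stable} are proved in Section \ref{section: similarity}.

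\section{The Five-Dimensional Fixed Set}\label{section: fixed set}
In this section we construct the manifold which will be fixed by $C$. Only the group $P$ acts for now.

Let $g=\gamma^m$, a generator of $P$, and let $\zeta=u(g)$. Let $K=\langle g^2\rangle$, and let $z$ be the element of order $2$. Let $R\subseteq\Q$ be the ring of fractions with denominator prime to $m$. We give the group rings of $G$ and $P$ the involution determined by $\gamma^*=-\gamma^{-1}$. The ring $RP$ is a product of semilocal principal ideal domains of three kinds.
\begin{enumerate}
\item[(I)] Two copies of $R$, belonging to the characters $1$ and $\sigma$. The involution interchanges them.
\item[(II)] The ring $R[i]$, on which the involution is trivial.
\item[(III)] The rings $R[e^{2\pi i/2^j}]$ for $3\le j\le a$. Each is an unramified quadratic extension of the subring fixed by the involution.
\end{enumerate}

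\subsection{Twisted Complex Structures}
\begin{definition}
A \emph{twisted complex structure} on a $P$-manifold $X$ is an invariant complex structure on $TX\oplus\sigma\oplus\R^j$, where $P$ acts trivially on $\R^j$, up to homotopy and addition of copies of $\C$.
\end{definition}

Let $S$ be the circle $\partial(D(\sigma)\times[-1,1])$ with its corners rounded. It is fixed by $K$, and its $P$-fixed points are $x=(0,-1)$ and $y=(0,1)$. Unitary automorphism groups of representations are connected. Hence a complex $P$-vector bundle over $S$ is determined by its fibers at $x$ and $y$, and these can be any two representations which agree on $K$.

Let $\alpha$ be the bundle with $\alpha_x=2u$ and $\alpha_y=2u'$, and let $A=D(\alpha)$. The outward normal of $S$ gives an isomorphism $TS\oplus\R\cong\sigma\oplus\R$. We obtain a twisted complex structure
\begin{equation}\label{eq: structure on A}
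TA\oplus\sigma\oplus\R^2\cong\alpha\oplus\big((\sigma\oplus\R)\otimes\C\big).
\end{equation}

\begin{prop}\label{prop: A bounds}
The manifold $\partial A$ bounds a twisted complex manifold on which $P$ acts freely.
\end{prop}
\begin{proof}
We first show that $S(2u)/P$ and $S(2u')/P$ are equal in $MU_3(BP)$. They have the same class in $H_3(BP)$, because $(1+2^{a-1})^2\equiv1$ modulo $2^a$. By the Atiyah--Hirzebruch spectral sequence, their difference is $j[S(u)/P\times\CP^1]$ for some integer $j$. It suffices to show that $2^a$ divides $j$.

A bordism realizing this relation gives a closed, semifree, stably complex $P$-manifold. Its fixed set consists of two points and $j$ copies of $\CP^1$ with trivial normal bundle. Apply the fixed point formula \cite{AtiyahSinger} to its equivariant Todd genus. We find that
\[
\varphi-\frac{j}{1-u},\qquad\text{where }\varphi=\frac1{(1-u)^2}-\frac1{(1-u')^2},
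\]
agrees with a virtual character on $P\setminus\{1\}$. The function $\varphi$ vanishes on $K\setminus\{1\}$. Since $a\ge3$, the number $(1-\zeta^2)^2$ divides $2$, so
\begin{equation}\label{eq: Todd}
\varphi(g)=\frac{4\zeta}{(1-\zeta^2)^2}\in2\Z[\zeta].
\end{equation}
Thus $\varphi=(1-\sigma)\varphi'$ away from the identity, where $\varphi'$ is any virtual character with $\varphi'(g)=\varphi(g)/2$. It follows that $j/(1-u)$ agrees there with a virtual character $\psi$. Then $j-(1-u)\psi$ is a multiple of the regular character. Evaluating at the identity shows that $2^a$ divides $j$.

Consequently there is a closed stably complex $P$-manifold $B$ of dimension $4$ which contains $D(2u')\sqcup-D(2u)$ and is free elsewhere. The part of $A$ over the edges $D(\sigma)\times\{\pm1\}$ is the product of these two disks with $D(\sigma)$, and \eqref{eq: structure on A} is the product structure there. Glue $A$ to $B\times D(\sigma)$ along this part. The boundary of the result is $P\times_KB'$, where $B'$ is a free stably complex $K$-manifold obtained from $B$ by surgery on its two fixed points. We need only arrange that $B'/K$ vanishes in $MU_4(BK)=MU_4$.

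The Todd genus and the signature give an isomorphism $MU_4\cong\Z^2$. Their values on $B'/K$ are the dimensions of the $K$-fixed parts of the equivariant Todd genus and the equivariant signature of $B$. Up to sign and conjugation, the values of these virtual characters at $g$ are \eqref{eq: Todd} and
\[
\left(\frac{1+\zeta}{1-\zeta}\right)^2-\left(\frac{1-\zeta}{1+\zeta}\right)^2=\frac{8\zeta(1+\zeta^2)}{(1-\zeta^2)^2}\in2\Z[\zeta].
\]
If a virtual character $\sum_{0\le j<2^a}c_ju^j$ has value in $2\Z[\zeta]$ at $g$, then $c_0-c_{2^{a-1}}$ is even. So the dimension $c_0+c_{2^{a-1}}$ of its $K$-fixed part is even. Therefore $[B'/K]=-2[B_0]$ for some $B_0$. Replacing $B$ with $B\sqcup(P\times B_0)$ finishes the proof.
\end{proof}

\subsection{Surgery to a Homology Sphere}
\begin{definition}
A closed, connected, twisted complex $P$-manifold $X=A\cup X_0$ is \emph{admissible} if $P$ acts freely on $X_0$ and $H_*(X;R)\cong H_*(S^5;R)$.
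\end{definition}

\begin{prop}\label{prop: X exists}
Admissible manifolds exist.
\end{prop}
\begin{proof}
The first Chern class could prevent surgery on $2$-spheres, so we begin by making it torsion. Let $\Phi$ be the homotopy fiber of $BU\to BU[\frac12]$. Then $\pi_1\Phi=\Z[\frac12]/\Z$ and $\pi_2\Phi=0$, and $\Phi\to BU$ is an isomorphism on mod $2$ homology.

Bordism of free twisted complex $P$-manifolds is represented by a Thom spectrum over $BU\times BP$ with orientation character $\sigma$. Its homology is $2$-primary torsion, as is that of the corresponding Thom spectrum over $\Phi\times BP$. Hence the map between these spectra is an equivalence. The manifold $\partial A/P$ has the $\Z[\frac12]$-cohomology of $S^3$, so its map to $BU$ lifts to $\Phi$. By Proposition \ref{prop: A bounds}, it bounds a manifold $X_0/P$ over $\Phi\times BP$.

After surgery on $0$-spheres and $1$-spheres, $X_0$ is connected and $\pi_1X_0$ injects into $\pi_1\Phi$. Put $X=A\cup X_0$. Its fundamental group is a finite $2$-group. So $H_1(X;R)=0$, and $H_2(X;R)$ is generated by spherical classes. As $\pi_2\Phi=0$, we may represent generators over $RP$ by disjoint framed spheres in $X_0/P$ on which surgery preserves the structure. Say there are $s$ of them, and let $\mathcal U\subseteq X$ be the preimage of their tubular neighborhoods.

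We recall the homological description of such surgeries from \cite[Chapter 6]{WallBook}, with coefficients in $R$. The intersection form on $H_2(\partial\mathcal U)$ is hermitian and hyperbolic. The meridians span a Lagrangian $J$, and the longitudes span a complementary Lagrangian $J'$. The kernel $L$ of the map to $H_2(X\setminus\operatorname{int}\mathcal U)$ is a Lagrangian summand isomorphic to $H_3(X,\mathcal U)$. Surgery produces an $R$-homology sphere exactly when $J'$ is complementary to $L$. Finally, for any $s\times s$ matrix $H$ over $\Z P$, there is a regular homotopy of the spheres which, up to isomorphism, replaces $J'$ by the graph of $H-H^*\colon J'\to J$.

Since $P$ acts freely off $S$ and $X$ and $S$ have Euler characteristic zero, $H_2(X;\Q)\cong H_3(X;\Q)$ as $\Q P$-modules. So $L$ has rank $s$ over every factor of $RP$. The ring $\Z P$ surjects onto the quotient of $RP$ by its Jacobson radical, and $2$ is invertible there. It therefore suffices to find, modulo the radical, a Lagrangian complementary to both $J$ and $L$.

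This is always possible over a pair of fields interchanged by the involution, and over a field with nontrivial involution. That accounts for the factors (I) and (III). Over a residue field of $R[i]$ the form is symmetric, and a common Lagrangian complement exists if and only if $s-\dim(J\cap L)$ is even. This parity is the same for all the residue fields, since it records the determinant $\pm1$ of an isometry over the domain $R[i]$ carrying $J$ to $L$. Adding one trivially embedded sphere increases $s$ by one and leaves $J\cap L$ unchanged, so we may assume that it is even.
\end{proof}

\subsection{The Torsion of an Admissible Manifold}
Let $X$ be admissible. Let $E$ be the complex of $\Z P$-modules obtained from $C_*(X)$ by truncating away the homology in degrees $0$ and $5$. It is quasi-isomorphic to $\widetilde C_*(X\setminus x)$. The set where $P$ fails to act freely on $X\setminus x$ is the contractible arc $S\setminus x$. Hence $E$ is quasi-isomorphic to a finite complex of finitely generated free $\Z P$-modules. It is $R$-acyclic. We write $E[j]$ for its $j$-fold suspension.

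\begin{definition}
A \emph{torsion of $X$} is the Reidemeister torsion in $K_1(RP)=(RP)^\times$ of a finite based free $\Z P$-complex quasi-isomorphic to $E[1]$.
\end{definition}

The torsions of $X$ form a coset of $(\Z P)^\times$.

\begin{lemma}\label{lem: torsion of X}
Let $\tau$ be a torsion of $X$.
\begin{enumerate}
\item The element $\tau/\tau^*$ is a unit of $\Z P$.
\item The norm to $\Q$ of the component of $\tau$ in $R[i]$ is a square.
\end{enumerate}
\end{lemma}
\begin{proof}
Poincar\'e duality for $X$ is symmetric and $P$-equivariant, with orientation character $\sigma$, and it passes to the truncation $E$. Since $E$ is equivalent to a finite free complex, it is a five-dimensional symmetric Poincar\'e complex over $\Z P$ in the sense of \cite{Ranicki}. In odd dimensions, duality takes a complex with torsion $\tau$ to one with torsion $\tau^*$. This proves the first part.

Let $D$ be a five-dimensional symmetric Poincar\'e complex over $\Z$ with finite homology, and let $|D|$ be the alternating product of the orders of its homology groups. By duality, $|D|$ equals $|H_2D|$ modulo squares. The group $H_2D$ has a nonsingular skew-symmetric linking form. It is therefore a sum of two isomorphic groups and at most one further copy of $\Z/2$ \cite{WallKilling}. So $|D|$ is a square if and only if $H_2D$ has even $2$-rank. By universal coefficients, this holds if and only if $\sum_{j\le2}\dim H_j(D;\mathbb F_2)$ is even. In particular, the condition depends only on $D\otimes\mathbb F_2$.

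Apply this to $D_\pm=E\otimes_{\Z K}\Z_\pm$, where we use a free model of $E$ and $g^2$ acts on $\Z_\pm$ by $\pm1$. These complexes agree modulo $2$. Up to sign and inversion, $|D_+|$ is the product of the two components of $\tau$ of kind (I). These agree up to sign by the first part, so $|D_+|$ is a square. Hence $|D_-|$ is a square. Up to inversion, $|D_-|$ is the norm in the statement.
\end{proof}

\begin{lemma}\label{lem: modification}
Let $\tau$ be a torsion of an admissible manifold and let $b$ be a unit of $(\Z/m)P$. There is a lift $\tilde b\in(RP)^\times$ of $b$ such that $\tilde b\tilde b^*\tau$ is a torsion of an admissible manifold.
\end{lemma}
\begin{proof}
Let $c\in\Z P$ be invertible modulo $m$. Take two trivial framed $2$-spheres in $X_0/P$, change them by a regular homotopy with mutual intersection number $c$, and perform surgery. Comparing the two ends of the trace shows that the torsion changes by that of the complex
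\[
\begin{pmatrix}0&c\\-c^*&0\end{pmatrix}\colon(\Z P)^2\to(\Z P)^2.
\]
This complex is $R$-acyclic, so the new manifold is admissible. The torsion is multiplied by $(cc^*)^{\pm1}$, with a sign independent of $c$. Choose $c$ so that $c^{\pm1}$ reduces to $b$.
\end{proof}

\section{The Normal Bundle}\label{section: normal bundle}
We now thicken an admissible manifold $X$ to a $G$-manifold with fixed point representations $V$ and $W$, and we show that its boundary bounds freely. Put $k=r+2$ and $d=2k+1=2r+5$.

\subsection{An Embedding in a Linear Sphere}
As a $P$-representation, $W=\sigma\oplus W_0$ with $W_0=2u'\oplus ru$. The group $P$ acts freely on the sphere $S(W\oplus\R)$ away from the circle $S=S(\sigma\oplus\R)$.

\begin{prop}\label{prop: embedding}
There is a $P$-embedding $X\to S(W\oplus\R)$, equal to the identity on $S$, whose normal bundle is a complex $P$-vector bundle $\nu$ with
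\[
\nu_x=2u'\oplus(r-2)u,\qquad\nu_y=ru.
\]
\end{prop}
\begin{proof}
Define $\nu$ over $S$ by these two fibers and pull it back to $A$. Both fibers of $\alpha\oplus\nu|_S$ are $W_0$, so this bundle is trivial. Choose a trivialization which is the identity at $y$. It identifies $D(\nu|_A)$ with a tubular neighborhood of $S$ in the sphere.

Let $\eta=TX\oplus\sigma\oplus\R^2\oplus\C^j$ be the complex bundle given by the twisted complex structure. Over $A$, \eqref{eq: structure on A} gives an isomorphism
\[
\eta\oplus\nu\cong W_0\oplus\big((\sigma\oplus\R)\otimes\C\big)\oplus\C^j.
\]
The inclusion of $\eta$ extends over the free cells of $X_0$, since the relevant Stiefel manifold is $2r$-connected. Let $\nu$ be its orthogonal complement.

The complement of the tubular neighborhood of $S$ is homotopy equivalent to $S(W_0)$, so the embedding of $\partial A$ extends to an equivariant map from $X_0$ to this complement. The isomorphism above stably identifies $TX_0\oplus\nu$ with the pullback of the tangent bundle of the sphere. On the boundary it is homotopic to the identification given by the derivative. As $d>6$, it destabilizes relative to the boundary. Apply Hirsch's theorem \cite{Hirsch} to the quotients by $P$ to get an immersion of $X_0/P$ with normal bundle $\nu$. Since $d\ge11$, general position makes it an embedding.
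\end{proof}

Let $N=D(\nu)$, let $F=S(\nu_y)\subseteq\partial N$, and let $\Omega$ be the closure of the complement of $N$ in the sphere. Let $C$ act on the fibers of $\nu$ through $\omega$. Then $N$ is a $G$-manifold with $N^C=X$, with $T_xN=V$, and with $T_yN=W$. The action is free on $N\setminus X$, since both $P$ and $C$ act freely there.

\begin{lemma}\label{lem: Thom}
Let $\Gamma$ be $P$ or $G$, and let $Y$ be a free $\Gamma$-complex containing $\partial N$. There is an exact triangle of complexes of $\Z\Gamma$-modules
\[
E[2r-1]\to C_*(Y,F)\to\widetilde C_*\big((N\cup Y)\setminus x\big),
\]
where $C$ acts trivially on $E$.
\end{lemma}
\begin{proof}
The third term is equivalent to the chain complex of $(N\cup Y)\setminus x$ relative to $D(\nu_y)$. The cofiber of the second map is therefore the quotient of $C_*(N\setminus x,\partial N)$ by $C_*(D(\nu_y),F)$. The group preserves the orientation of $\nu$, so the Thom isomorphism identifies this quotient with $C_*(X\setminus x,y)[2r]$.
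\end{proof}

Taking $Y=\Omega$, we see that the Reidemeister torsion of $(\Omega,F)$ is a torsion of $X$.

\subsection{Framed Bordism}
By a \emph{framing} of a $G$-manifold or a $P$-manifold, we mean an equivariant isomorphism between its tangent bundle and the product bundle $W$, after adding trivial representations to each. The sphere $S(W\oplus\R)$ is framed, so $\Omega$ is a framed $P$-manifold.

\begin{prop}\label{prop: capping}
There is a compact, framed, $(k-1)$-connected free $G$-manifold $M_0$ with boundary $\partial N$. It may be chosen to be bordant to $\Omega$, relative to the boundary, as a framed free $P$-manifold.
\end{prop}
\begin{proof}
We claim that the covering map
\[
(\partial N/P,F/P)\to(\partial N/G,F/G)
\]
is an isomorphism on integral homology. The deck transformations extend to the circle action by scalars, so the claim holds after inverting $m$. Next, $\partial N$ and $\partial N/C$ are bundles over the $R$-homology sphere $X$ with connected structure group. Their $R$-homology relative to a fiber is the tensor product of $H_5(X;R)$ with the homology of the fiber. The element $g$ acts on this by $-1$, so both pairs above are $R$-acyclic. The claim follows.

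The covering map is thus an isomorphism on relative $KO$-theory. Over $F$, the framing inherited from the sphere may be taken to be the linear framing given by $T_yN=W$, which is $G$-equivariant. Hence the framing of $\partial N$ is homotopic to a $G$-equivariant one.

Bordism of framed free $G$-manifolds is represented by the Thom spectrum of $-W$ over $BG$. Its homology is $H_*(G;\Z^\sigma)$, up to a shift, and is annihilated by $2$. The same holds for $P$. As $C$ has odd order, the transfer from $G$ to $P$ is a homology isomorphism, and so it is an isomorphism on bordism groups.

Injectivity shows that $\partial N$ bounds a framed free $G$-manifold $M_0$. Surjectivity lets us add a closed manifold to $M_0$ so that it becomes bordant to $\Omega$. Surgery below the middle dimension then makes $M_0$ $(k-1)$-connected.
\end{proof}

\section{Reidemeister Torsion}\label{section: torsion}
We would like to replace $M_0$ by a manifold whose union with $N$ is a homotopy sphere. In this section we find the torsion which such a manifold should have. We refer to \cite{Milnor} for the basic properties of torsion.

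\subsection{The Torsion of the Boundary}
We write $\doteq$ for equality of complex numbers up to a root of unity. Our convention is that the lens space $S(rt)/G$ has torsion $(\gamma-1)^r$. Define
\[
\delta=1+\gamma+\cdots+\gamma^{n/2}\in\Z G,
\]
so that $\delta(\gamma-1)=\gamma z-1$. For a character $\chi\ne1$, the number $\chi(\delta)$ is $1$ if $\chi(z)=1$, and it is $(1+\chi(\gamma))/(1-\chi(\gamma))$ otherwise. It follows that
\begin{equation}\label{eq: delta}
\chi(\delta/\delta^*)=\chi(z\delta^2)\qquad\text{for }\chi\neq1,\sigma.
\end{equation}

\begin{lemma}\label{lem: duality torsion}
Let $Y$ be a finite free $G$-complex such that $(Y/G,\partial N/G)$ is a $d$-dimensional Poincar\'e pair with fundamental group $G$ and orientation character $\sigma$. Suppose $H_*(Y,F)$ is finite, and let $T\in(\Q G)^\times$ be the Reidemeister torsion of $(Y,F)$. For $\chi\ne1,\sigma$, the value at $\chi$ of the torsion of Poincar\'e duality is, up to a root of unity,
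\[
\chi\big(T/(T^*\delta^2)\big).
\]
The same holds for $P$, with $\delta_P=1+g+\cdots+g^{2^{a-1}}$ in place of $\delta$.
\end{lemma}
\begin{proof}
Write $\Delta$ for torsion with coefficients in $\chi$. The element $\gamma z$ acts on $t'$ as $\gamma$ acts on $t$. So
\[
\Delta(F/G)\doteq\chi(\gamma-1)^r,\qquad\Delta(S(\nu_x)/G)\doteq\chi(\delta)^2\chi(\gamma-1)^r.
\]
The part of $\partial N/G$ over $S$ is a double mapping cylinder. Its ends are these two lens spaces, and its middle is $S(rt)/\langle\gamma^2\rangle$, which has torsion $\chi(\gamma^2-1)^r$.

Over $X_0/P$, the manifold $\partial N/G$ is a circle bundle over the projective bundle of $\nu$. Its fiber represents a generator $h$ of $C$. Relative to the part over $\partial X_0/P$, the base has Euler characteristic zero. If $\chi(h)\ne1$, each cell of the base contributes $\chi(h-1)^{\pm1}$ according to the parity of its dimension, and the product is $1$. If $\chi(h)=1$, the base is relatively $\chi$-acyclic, because $(X,S)$ is. The relative complex of the total space is then an extension of two copies of the relative complex of the base, one of them shifted by one degree. Again the contribution is $1$. Thus
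\[
\Delta(\partial N/G)\doteq\chi(\delta)^2\,\frac{\chi(\gamma-1)^r}{\chi(\gamma+1)^r}.
\]

Now $\Delta(Y/G)\doteq\chi(T)\chi(\gamma-1)^r$, so $\Delta(Y/G,\partial N/G)\doteq\chi(T/\delta^2)\chi(\gamma+1)^r$. Since $d$ is odd, the complex $C^{d-*}(Y)$ has torsion $\chi(T^*)\chi(\gamma+1)^r$ up to a root of unity. The torsion of duality is the ratio of these two numbers. The argument for $P$ is the case $m=1$.
\end{proof}

\subsection{Matching the Torsion of the Fixed Set}
For a subgroup $H$, let $\widehat H$ denote the sum of its elements. Put $\Lambda=\Z G/(\widehat C)$. Then $\Z G$ is the pullback of $\Z P$ and $\Lambda$ over $(\Z/m)P$, and this remains true after tensoring with $R$. Because $\gamma z$ generates $G$, the element $\delta$ is a unit of $\Z G/(\widehat G)$, and hence of $\Lambda$.

We will use two facts about a finite cyclic group $\Gamma$. First, $K_1(\Z\Gamma)=(\Z\Gamma)^\times$. Second, by Higman's theorem, a unit of $\Z\Gamma$ all of whose character values are roots of unity lies in $\pm\Gamma$. Both can be found in \cite{Oliver}.

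\begin{prop}\label{prop: matching}
There are an admissible manifold $X$ and an element $T\in(RG)^\times$ with the following properties.
\begin{enumerate}
\item The image of $T$ in $RP$ is a torsion of $X$.
\item The image of $T$ in $R\otimes\Lambda$ is a unit of $\Lambda$.
\item $\chi(T/T^*)\doteq\chi(\delta)^2$ for all $\chi\ne1,\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
Start with any admissible $X$, and let $\tau$ be the torsion of $(\Omega,F)$. The manifold $\Omega/P$ has simple Poincar\'e duality. By Lemma \ref{lem: duality torsion}, $\chi(\tau/\tau^*)\doteq\chi(\delta_P)^2$ for all characters $\chi\ne1,\sigma$ of $P$.

Let $\delta_0$ be the image of $\delta$ in $\Z P$. Both $\delta_0$ and $\delta_P$ are units modulo $\widehat P$, and both have augmentation $1+2^{a-1}$ modulo $2^a$. A unit of $\Z P/(\widehat P)$ with augmentation $1$ modulo $2^a$ lifts to a unit of $\Z P$ with augmentation $1$. Let $e$ and $\varepsilon$ be such lifts of $\delta_0/\delta_P$ and $z\delta_0^2$.

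Replace $\tau$ with $e\tau$. By \eqref{eq: delta} and Lemma \ref{lem: torsion of X}, $\tau/\tau^*$ and $\varepsilon$ are now units of $\Z P$ whose character values differ by roots of unity. So $\tau/\tau^*=\pm g^j\varepsilon$. Both $\tau/\tau^*$ and $\varepsilon$ have component $1$ in $R[i]$; for $\varepsilon$, this uses $a\ge3$. Hence $\pm g^j$ is a power of $-g^2=g/g^*$. After multiplying $\tau$ by a power of $g$, we have
\begin{equation}\label{eq: normalized}
\tau/\tau^*=\varepsilon.
\end{equation}

We also have $\delta_0/\delta_0^*\equiv\varepsilon$ modulo $m$. On the factors (II) and (III), this is \eqref{eq: delta}. On the factors (I), the components of $\delta_0$ are $1+n/2$ and $1$, while both components of $\varepsilon$ are $1$. Therefore the image $v$ of $\tau/\delta_0$ in $(\Z/m)P$ satisfies $v=v^*$.

We claim that $v=cbb^*$ for some $c\in(\Z/m)^\times$ and some unit $b$. The component of $\delta_0$ in $R[i]$ is $1$. By Lemma \ref{lem: torsion of X}, the component of $v$ in $(\Z/m)[i]$ has norm $c_1^2$ for some $c_1\in(\Z/m)^\times$. By Hilbert's Theorem 90, this component has the form
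\[
c_1\beta/\bar\beta=c\beta^2,\qquad\text{where }c=c_1/(\beta\bar\beta)\in(\Z/m)^\times.
\]
On the factors (I), every invariant unit has the form $bb^*$. The same is true on the factors (III), because the norm of an unramified extension of finite rings is surjective on units. Applying this to $v/c$ proves the claim.

By Lemma \ref{lem: modification}, applied to $b^{-1}$, we may change $X$ so that $\tau\equiv c\delta_0$ modulo $m$. This preserves \eqref{eq: normalized}. Represent $c$ by a positive odd integer $2l+1$, let $h$ generate $C$, and put
\[
\kappa=h^{-l}+h^{-l+1}+\cdots+h^l.
\]
This is a unit of $\Lambda$ which satisfies $\kappa^*=\kappa$ and reduces to $c$. So the pair $(\tau,\kappa\delta)$ defines a unit $T$ of the pullback $RG$. The first two properties hold by construction. The third follows from \eqref{eq: normalized} when $\chi$ is trivial on $C$, and from \eqref{eq: delta} otherwise.
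\end{proof}

\section{Surgery on the Complement}\label{section: surgery}
Fix $X$ and $T$ as in Proposition \ref{prop: matching}. Let $N$, $\Omega$ and $M_0$ be obtained from this $X$ as in Section \ref{section: normal bundle}, and put $M=N\cup M_0$.

\subsection{A Simple Poincar\'e Pair}
\begin{prop}\label{prop: Poincare}
There is a finite, $k$-connected, free $G$-complex $Y$ containing $M_0$ with the following properties.
\begin{enumerate}
\item $N\cup Y$ is homotopy equivalent to $S^d$.
\item $(Y/G,\partial N/G)$ is a simple Poincar\'e pair.
\item The inclusion $M_0/G\to Y/G$ is a degree one normal map.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the localization sequence
\[
K_1(\Z G)\to K_1(RG)\xrightarrow{\ \partial\ }K_0(\Z G,R)\to K_0(\Z G).
\]
The third term is the Grothendieck group of perfect complexes whose homology is finite of order prime to $m$. Since $\Z[\frac1m]G=\Z[\frac1m]P\times\Lambda[\frac1m]$, it is the direct sum of the corresponding groups for $\Z P$ and $\Lambda$. The complex $E$, with trivial $C$-action, belongs to the first summand. The first two properties of $T$ say that
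\begin{equation}\label{eq: boundary of T}
\partial T=[E[1]].
\end{equation}
In particular, $E$ is equivalent to a finite free $\Z G$-complex. By Lemma \ref{lem: Thom}, so is $\widetilde C_*(M\setminus x)$.

The pair $(M\setminus x,M_0)$ is $(2r-1)$-connected, and $2r-1\ge k+1$ because $r\ge4$. So $M\setminus x$ is $(k-1)$-connected. By duality its reduced homology lies in degrees $k$ and $k+1$, and it is torsion-free in degree $k+1$.

Attach finitely many free $(k+1)$-cells to kill $\pi_k$. The remaining homology lies in degree $k+1$. It is torsion-free and has a finite free resolution, so it is stably free. Add trivially attached $(k+1)$-cells to make it free, and then kill it with free $(k+2)$-cells. By the connectivity of the pair, all of these cells can be attached to $M_0$. Let $Y$ be the resulting complex.

Now $(N\cup Y)\setminus x$ is contractible. Hence $N\cup Y\simeq S^d$, and $M\to N\cup Y$ has degree one. Both $N\cup Y$ and $(N,\partial N)$ satisfy Poincar\'e duality over $\Z$, so $(Y,\partial N)$ does too, by the five lemma. As $Y$ is simply connected and $G$ is finite, the quotient is a Poincar\'e pair. The framing of $M_0$ makes the inclusion a normal map, covered by a map to the bundle $Y\times_GW$.

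By Lemma \ref{lem: Thom}, $C_*(Y,F)\simeq E[2r-1]$. So $Y$ is $(2r-2)$-connected, and in particular $k$-connected. By \eqref{eq: boundary of T}, the torsion of $(Y,F)$ differs from $T$ by an element of $K_1(\Z G)$. After attaching cells which realize this element and preserve the homotopy type, we may assume that the torsion is $T$.

Represent the torsion of Poincar\'e duality by a unit of $\Z G$. Its values at $1$ and $\sigma$ are $\pm1$. Its other character values are roots of unity, by Lemma \ref{lem: duality torsion} and the third property of $T$. It therefore lies in $\pm G$, and duality is simple.
\end{proof}

\subsection{The Surgery Obstruction}
We use the following case of Wall's calculations \cite[Section 2.4]{WallVI}; see also \cite[Section 12]{HambletonTaylor}. The groups denoted $L'$ there agree with $L^s$ for cyclic groups.

\begin{theorem}[Wall]\label{thm: Wall}
For $d$ odd, the inclusion $\iota\colon P\to P\times C$ induces an isomorphism $L^s_d(\Z P,\sigma)\to L^s_d(\Z G,\sigma)$. The group $L^h_d(\Z P,\sigma)$ is a finite $2$-group.
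\end{theorem}

\begin{prop}\label{prop: obstruction}
The map $M_0/G\to Y/G$ is normally bordant, relative to the boundary, to a homotopy equivalence.
\end{prop}
\begin{proof}
Let $\theta\in L^h_d(\Z G,\sigma)$ be the surgery obstruction. Its transfer $\iota^*\theta$ is the obstruction of $M_0/P\to Y/P$. We first show that this vanishes.

Let $Z$ be the framed free $P$-bordism from $M_0$ to $\Omega$ given by Proposition \ref{prop: capping}. It has dimension $2k+2$, so we may make it $k$-connected by surgery in its interior. The manifold $\Omega$ is $k$-connected by Alexander duality and general position. Thus $(Z,\Omega)$ is $k$-connected. By duality, $H^j(Z/P,M_0/P)$ vanishes with all local coefficients for $j\ge k+2$. Since $Y$ is $k$-connected, obstruction theory extends the inclusion of $M_0$ to a $P$-map $Z\to Y$. The framing makes this a normal bordism.

Its other end $\Omega\to Y$ has degree one and is the identity on $\partial N$. Gluing in $N$ gives a degree one map between spaces homotopy equivalent to $S^d$. By the Mayer--Vietoris sequence, $\Omega\to Y$ is a homology isomorphism, and hence a homotopy equivalence. So $\iota^*\theta=0$.

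Because $(Y/G,\partial N/G)$ is a simple Poincar\'e pair, $\theta$ lifts to $L^s_d(\Z G,\sigma)$. By Theorem \ref{thm: Wall}, $\theta=\iota_*\theta_0$ for some $\theta_0\in L^h_d(\Z P,\sigma)$. As $G=P\times C$,
\[
m\theta_0=\iota^*\iota_*\theta_0=0.
\]
Since $m$ is odd, $\theta_0=0$. Therefore $\theta=0$, and the proposition follows from \cite[Theorem 3.2]{WallBook}, in its form for homotopy equivalences.
\end{proof}

\subsection{Proof of Theorem \ref{thm: realization}}
\Realization*
\begin{proof}
By Proposition \ref{prop: obstruction}, there is a free $G$-manifold $M_0'$ with boundary $\partial N$ which is homotopy equivalent to $Y$ relative to $\partial N$. Put $\Sigma=N\cup M_0'$. This is a closed smooth $G$-manifold, and $\Sigma\simeq N\cup Y\simeq S^d$.

The action is free outside $X$. Let $H$ be a nontrivial subgroup. If $H\subseteq C$, then $\Sigma^H=X$. If $H$ contains $P$, then $\Sigma^H=\{x,y\}$. In every other case $H\cap P$ is a nontrivial subgroup of $K$, and $\Sigma^H=S$. The representations at $x$ and $y$ are those of $N$, namely $V$ and $W$.

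Finally, $\gamma$ reverses the orientation of $\Sigma$, so $\Sigma$ has order at most $2$ in the group of homotopy spheres. In dimension $13$ this group is $\Z/3$ \cite{KervaireMilnor}.
\end{proof}

\section{Topological Similarity}\label{section: similarity}
An equivariant homeomorphism preserves the fixed set of each subgroup. So it is enough to distinguish the $P$-representations
\[
V^C=\sigma\oplus2u,\qquad W^C=\sigma\oplus2u'.
\]
For this we use the following result of \cite{CS99}; see also \cite{CSSW}.

\begin{theorem}[Cappell--Shaneson]\label{thm: dimension five}
Topologically similar real representations of a finite cyclic group are isomorphic if their dimension is at most five.
\end{theorem}

\Counterexample*
\begin{proof}
Take the diffeomorphism $\gamma$ given by Theorem \ref{thm: realization} with $r=4$. The action it generates is of Smith type. If $V$ and $W$ were topologically similar, then $V^C$ and $W^C$ would be isomorphic by Theorem \ref{thm: dimension five}. But $u'=u^{1+2^{a-1}}$, and $1+2^{a-1}\not\equiv\pm1$ modulo $2^a$ when $a\ge3$.
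\end{proof}

\subsection{Stable Similarity}
Let $R_{\mathrm{Top}}(P)$ be the quotient of $RO(P)$ by the differences of stably topologically similar representations. Hambleton and Pedersen describe this group for cyclic $2$-groups in \cite{HambletonPedersenI,HambletonPedersenII}. We need only the following case, which is recorded in the introduction of \cite{HambletonPedersenI}.

\begin{theorem}\label{thm: order four}
If $P=\Z/8$ and $u$ is a faithful character, then $u-u^5$ has order $4$ in $R_{\mathrm{Top}}(P)$.
\end{theorem}

\Stable*
\begin{proof}
Here $P=\Z/8$ and $u'=u^5$. Use the same diffeomorphism as above. Suppose $V\oplus U$ and $W\oplus U$ are topologically similar for some representation $U$ of $G$. Taking $C$-fixed sets gives a $P$-homeomorphism
\[
2u\oplus\sigma\oplus U^C\to2u^5\oplus\sigma\oplus U^C.
\]
So $2(u-u^5)$ vanishes in $R_{\mathrm{Top}}(P)$, which contradicts Theorem \ref{thm: order four}.
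\end{proof}

\end{document}
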